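\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Gen}{\mathcal{S}}
\newcommand{\ii}{\mathbf{i}}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\spec}{spec}

\title[Explicit Strong Convergence]{Explicit Strongly Convergent\\
Representations of Free Groups\\ via Quantum Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

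\begin{abstract}
A sequence of unitary representations of a group \emph{converges strongly} if
the norm of every element of the group algebra converges to its norm in the
regular representation. For free groups, finite-dimensional examples are
supplied by random matrix theory, and it has been an open problem to write one
down. In this paper we give such a sequence by a fixed recursion which involves
neither sampling nor search. The construction replaces random matrices by
\emph{quantum random matrices} with fermionic entries. These are square roots
of Biane--Perelomov--Popov matrices, and unitary invariance gives a
deterministic bound on all of their compressions at once. The proof uses no
earlier strong convergence theorem. The dimensions of the representations are
extremely large.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Strong convergence}
Let $\FF_2$ be the free group on $g_1,g_2$, let $|w|$ be the length of a
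reduced word $w$, and let $\lambda$ be the left regular representation. A
sequence $\rho_n$ of finite-dimensional unitary representations of $\FF_2$
\emph{converges strongly} if
\begin{equation}\label{eq:strong}
 \lim_{n\to\infty}\|\rho_n(z)\|=\|\lambda(z)\|
 \qquad\text{for every } z\in\C[\FF_2].
\end{equation}
Voiculescu \cite{V93} observed that the existence of such a sequence would
show that $\operatorname{Ext}(C^*_r(\FF_2))$ is not a group. Existence was
proved by Haagerup and Thorbj{\o}rnsen \cite{HT} using Gaussian random
matrices. It is now known that independent Haar unitaries \cite{CM} converge
strongly, and so do independent random permutations once the constant vectors
are removed \cite{BC19,CGTV}.

\subsection{The problem of explicit examples}
These theorems say that most sequences satisfy \eqref{eq:strong}, but they do
not exhibit one.

\begin{problem}\label{prob:main}
Construct explicit finite-dimensional unitary representations of a
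nonabelian free group which converge strongly.
\end{problem}

The problem is recorded by Magee \cite[Section 2.2]{Magee}; see also
Bordenave--Collins \cite[Section 1]{BC23} and van Handel
\cite[Section 2.2]{vH}. Convergence of normalized traces is easy to arrange,
since any sequence of finite quotients of growing girth will do. This locates
all but a vanishing fraction of the eigenvalues of a self-adjoint $\rho_n(z)$.
The difficulty is to exclude the remaining \emph{outliers}, for every $z$.

\subsection{Quantization as derandomization}
A quantum random matrix is a matrix whose entries lie in a noncommutative
probability space. The basic example is the \emph{Biane--Perelomov--Popov
(BPP) matrix}
\begin{equation}\label{eq:BPP}
 \sum_{a,a'=1}^p e_{aa'}\otimes\varphi(e_{aa'})
\end{equation}
of a representation $\varphi$ of $\mathfrak{gl}_p$ \cite{PP,Biane}. Collins,
Novak and \'Sniady \cite{CNS} proved that independent BPP matrices are
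asymptotically free in every semiclassical limit. Their argument rests on
three features of these matrices: unitary invariance, a spectrum dictated by
representation theory, and an expansion of mixed moments over permutations in
which the noncommutativity of the entries is asymptotically negligible.

When the entries act on a finite-dimensional space, a quantum random matrix is
one specific complex matrix. This suggests using the same three features to
attack Problem \ref{prob:main}. Independent BPP matrices will not do as they
stand, since highest weight vectors give them a common eigenvector. We use a
fermionic square root of \eqref{eq:BPP}, in which the exclusion principle caps
the highest weights, and from it we build a substitute for a random sign.

Write $\tr$ for the normalized trace on $\Mat_N=\Mat_N(\C)$, and put
$\|x\|_2=\tr(x^*x)^{1/2}$ and $\rk x=N^{-1}\rank x$. We identify $x\in\Mat_N$
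with $x\otimes1\in\Mat_N\otimes\Mat_{N'}=\Mat_{NN'}$, which preserves both
norms, $\tr$ and $\rk$. A \emph{symmetry} is a Hermitian unitary. For integers
$N\ge1$ and $M\ge10$, formula \eqref{eq:Gamma} below defines a matrix
$\Gamma\in\Mat_N\otimes\Mat_{N'}$, where $N'$ depends on $N$ and $M$. We call
it the \emph{quantum sign of precision $M$} over $\Mat_N$.

\begin{theorem}\label{thm:sign}
The quantum sign $\Gamma$ is a symmetry, and $\|x\Gamma y\|\le 200/M$ for all
contractions $x,y\in\Mat_N$ with $\rk x,\rk y\le M^{-20}$.
\end{theorem}

Neither the hypothesis nor the bound depends on $N$, so the theorem can be
iterated. To \emph{adjoin} a quantum sign to $\Mat_N$ means to pass to the
algebra $\Mat_{NN'}$ containing $\Gamma$. A second sign is then adjoined to
all of $\Mat_{NN'}$, and so on.

\subsection{Main results}\label{sec:main}
Embed $\FF_2$ in $\SL_2(\Z)$ by Sanov's matrices \cite{Sanov},
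\[
 g_1\mapsto\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad
 g_2\mapsto\begin{pmatrix}1&0\\2&1\end{pmatrix},
\]
and let $\sigma_L$ be the permutation representation of $\FF_2$ given by left
multiplication on $\SL_2(\Z/4^L\Z)$. Define $T(0)=1$ and $T(j+1)=2^{T(j)}$.
For $n\ge3$ put
\[
 \theta=\frac{\pi}{n},\qquad k=n^2,\qquad L=T(2k+2),\qquad
 M_t=T(2k-t)\quad(1\le t\le k),
\]
and let $X=\SL_2(\Z/4^n\Z)$ and $N_0=\dim\sigma_L$.

Start from $\Mat_{N_0}$. Run through the triples
$(t,v,j)\in\{1,\dots,k\}\times X\times\{1,2\}$ in lexicographic order, and for
each one adjoin a quantum sign $\Gamma_{t,v,j}$ of precision $M_t$ to the
current algebra. The triples with first entry $t$ form \emph{round $t$}, and
$\Mat_{N_t}$ denotes the algebra reached at the end of that round. Set
\[
 D_{t,j}=\sum_{v\in X}e_{vv}\otimes\Gamma_{t,v,j}
 \ \in\ \End(\C^X)\otimes\Mat_{N_t},
\]
and define a unitary representation of $\FF_2$ by
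\begin{equation}\label{eq:rho}
 \rho_n(g_j)=\big(\sigma_n(g_j)\otimes\sigma_L(g_j)\big)\,
 e^{\ii\theta D_{1,j}}e^{\ii\theta D_{2,j}}\cdots e^{\ii\theta D_{k,j}},
 \qquad j=1,2.
\end{equation}
Our first main result solves Problem \ref{prob:main}.

\begin{theorem}\label{thm:main}
The representations \eqref{eq:rho} converge strongly.
\end{theorem}

The same follows for the free group of any finite or countable rank.
Indeed, the elements $g_1^jg_2g_1^{-j}$ are free, and the restriction of
$\lambda$ to a subgroup is a multiple of the regular representation of that
subgroup.

Our second main result gives a rate. Let $\Gen=\{g_1^{\pm1},g_2^{\pm1}\}$. A
\emph{pencil of size $m$} is an element
\[
 f=a_e+\sum_{s\in\Gen}a_s\otimes s\ \in\ \Mat_m\otimes\C[\FF_2],
 \qquad a_e=a_e^*,\quad a_{s^{-1}}=a_s^*.
\]
Representations are applied to the second tensor factor.

\begin{theorem}\label{thm:rate}
There is an absolute constant $C$ such that, for every $n\ge3$ and every
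pencil $h$ of size at most $2^n$,
\[
 \max\spec\rho_n(h)\le\max\spec\lambda(h)+Cn^{-1/6}\|\lambda(h)\|.
\]
\end{theorem}

Let us say exactly in what sense \eqref{eq:rho} is explicit. The matrices are
produced by a fixed sequence of sums, products, tensor products, applications
of given functions to Hermitian matrices, and Gram--Schmidt
orthonormalizations. Their entries are algebraic numbers. No candidates are
compared, and the construction never refers to a test element $z$. On the
other hand, it is not efficient: $\dim\rho_n$ is a tower of exponentials whose
height is itself a tower. It does not give permutation representations, and it
says nothing about the number-theoretic candidates discussed in \cite{vH}.

\subsection{Relation with previous results}
The closest results are algorithmic. O'Donnell and Wu \cite{OW} derandomize
the Bordenave--Collins theorem by running through the seeds of a pseudorandom
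generator and testing the outcomes. Wang, Lau and Zhou \cite{WLZ} give
algorithms which find an outcome of a random matrix model obeying the norm
bounds of free probability. These algorithms run in polynomial time, and in
that respect they are far superior to \eqref{eq:rho}. Their output, however,
is selected by means of the spectral quantities to be controlled, and no
formula for it results.

Explicit substitutes for particular features of free unitaries have recently
been found in quantum information theory. Shou and Gorshkov \cite{SG} imitate
enough free behavior to violate the additivity of minimum output entropy.
Cheng, Lovitz and Wu \cite{CLW} obtain unbounded violations by modifying the
channel so as to compensate for the exceptional directions of their unitaries.
To our knowledge, Theorem \ref{thm:main} is the first construction without
search which gives the exact limiting norm of every polynomial. Since its proof
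does not use \cite{HT} or its successors, it also reproves that
$C^*_r(\FF_2)$ is an MF algebra.

Several ingredients are borrowed. Asymptotic freeness of matrices with
fermionic entries goes back to Voiculescu \cite{V91}, and the use of invariance
together with the Perelomov--Popov eigenvalues follows \cite{Biane,CNS}. Placing
signs on the edges of a graph is the idea of Bilu and Linial \cite{BL}, and
\eqref{eq:rho} is modelled on unitary Brownian motion, whose strong convergence
is proved in \cite{CDK}. Formula \eqref{eq:Gamma} is a Halmos dilation
\cite{Halmos}. The parametrization of pencils in Lemma \ref{lem:path} is a form
of the tree recursion behind Lehner's norm formula \cite{Lehner} and the
Ihara--Bass formula of \cite{BC19}. The reduction to pencils is due to Pisier
\cite{Pisier}.

\subsection{Organization and proof strategy}
Section \ref{sec:fermion} introduces the fermionic matrices, and Section
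\ref{sec:sign} turns them into quantum signs. Section \ref{sec:mean} proves two
estimates on the partial products in \eqref{eq:rho}. The first implies that,
after each round, the outliers span a subspace of tiny relative dimension. The
second says that on \emph{every} such subspace the signs of the next round
behave, to second order, like free variables.

Section \ref{sec:norm} combines these estimates. A pencil which is positive in
$\lambda$ is joined by a path to one which is positive in every unitary
representation. We advance along this path by one step per round. On the space
of outliers, the term of order $\theta$ is negligible and the terms of order
$\theta^2$ cancel. Positivity is therefore lost by only $O(\theta^3)$ per round,
and there are $O(\theta^{-2})$ rounds.

The symbol $O(\cdot)$ denotes a bound in operator norm. Implied constants, and
the threshold in the phrase ``$n$ large'', are absolute.

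\section{Fermionic Quantum Random Matrices}\label{sec:fermion}

\subsection{A square root of a BPP matrix}
Consider matrices $\psi_{ab}$, $1\le a\le p$, $1\le b\le q$, satisfying the
canonical anticommutation relations
\begin{equation}\label{eq:CAR}
 \psi_{ab}\psi_{cd}+\psi_{cd}\psi_{ab}=0,\qquad
 \psi_{ab}\psi_{cd}^*+\psi_{cd}^*\psi_{ab}=\delta_{ac}\delta_{bd}.
\end{equation}
In the \emph{standard} solution the pairs $(a,b)$ are listed
lexicographically, and the $j$th matrix is
\[
 \begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(j-1)}\otimes
 \begin{pmatrix}0&0\\1&0\end{pmatrix}\otimes 1^{\otimes(pq-j)}.
\]
These are the creation operators on the exterior algebra
$\Lambda(\C^p\otimes\C^q)$. Every solution of \eqref{eq:CAR} is unitarily
equivalent to a multiple of the standard one.

\begin{lemma}\label{lem:PP}
Under \eqref{eq:CAR}, the $p\times q$ block matrix
$\Psi=\sum e_{ab}\otimes\psi_{ab}$ satisfies $\|\Psi\|^2\le p+q$.
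\end{lemma}

\begin{proof}
We may take the standard solution. The natural action of $\mathfrak{gl}_p$ on
the exterior algebra is $\varphi(e_{aa'})=\sum_b\psi_{ab}\psi_{a'b}^*$, so
$\Psi\Psi^*$ is the BPP matrix \eqref{eq:BPP}. Since $\varphi(e_{11})\le q$,
every highest weight $\nu$ occurring in $\varphi$ has $\nu_1\le q$.

The eigenvalues of the BPP matrix of the irreducible module $V_\nu$ are among
the numbers $\nu_i+p-i$ \cite{PP}. We recall the reason. The quadratic Casimir
acts on $V_\nu$ by $\Omega(\nu)=\sum_j\nu_j(\nu_j+p+1-2j)$. On
$(\C^p)^*\otimes V_\nu$ it acts by $p+\Omega(\nu)$ minus twice the BPP matrix.
The highest weights $\nu'$ of this tensor product are obtained by lowering one
coordinate $\nu_i$ by $1$, and $p+\Omega(\nu)-\Omega(\nu')=2(\nu_i+p-i)$. Hence
$\|\Psi\Psi^*\|\le q+p-1$.
\end{proof}

\subsection{Unitary invariance}
Take the standard solution with $p=q=N$. The \emph{fermionic matrix} over
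$\Mat_N$ is
\[
 F=\frac{\Psi+\Psi^*}{\sqrt{8N}}\ \in\ \Mat_N\otimes\Mat_{2^{N^2}}.
\]
We speak of adjoining $F$ to $\Mat_N$, as we did for signs.

\begin{proposition}\label{prop:compress}
For all $x,y\in\Mat_N$,
\[
 \|xFy\|\le\|x\|\,\|y\|\,\max(\rk x,\rk y)^{1/2}.
\]
In particular, $\|F\|\le1$.
\end{proposition}

\begin{proof}
Assume $x,y\ne0$. Let $u\colon\C^p\to\C^N$ and $v\colon\C^q\to\C^N$ be
isometries onto the ranges of $x^*$ and $y$, so that
$x\Psi y=xu\,(u^*\Psi v)\,v^*y$. The entries of $u^*\Psi v$ are linear
combinations of the $\psi_{ab}$ with orthonormal coefficient vectors, so they
again satisfy \eqref{eq:CAR}. Lemma \ref{lem:PP} gives
$\|x\Psi y\|\le\|x\|\|y\|\sqrt{p+q}$. The same bound holds for
$x\Psi^*y=(y^*\Psi x^*)^*$. Finally,
$2\sqrt{(p+q)/(8N)}\le\sqrt{\max(p,q)/N}$.
\end{proof}

\subsection{Mixed moments}
The entries $F_{ab}=(\psi_{ab}+\psi_{ba}^*)/\sqrt{8N}$ satisfy
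\[
 F_{ab}F_{cd}+F_{cd}F_{ab}=\frac{\delta_{ad}\delta_{bc}}{4N}.
\]
An odd product of entries has trace zero, by parity. For an even product, move
the first factor to the end, use cyclicity of the trace, and iterate. The
result is the fermionic Wick formula: a sum over pairings $\omega$, in which each
pair contributes half of its anticommutator and the sign is $-1$ to the number
$\operatorname{cr}(\omega)$ of crossings. Summing over matrix indices, we obtain
for $x_1,\dots,x_l\in\Mat_N$
\begin{equation}\label{eq:Wick}
 \tr(Fx_1\cdots Fx_l)=8^{-l/2}\sum_{\omega}(-1)^{\operatorname{cr}(\omega)}
 N^{\cyc(\omega\gamma)-1-l/2}\tr_{\omega\gamma}(x_1,\dots,x_l).
\end{equation}
Here $\omega$ runs over the pairings of $\{1,\dots,l\}$, $\gamma$ is the cycle
$(1\,2\,\dots\,l)$, $\cyc$ counts cycles, and $\tr_{\omega\gamma}$ is the product
of normalized traces along the cycles of $\omega\gamma$. In particular,
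\begin{equation}\label{eq:moments}
 \tr(Fx)=0,\qquad \tr(FxFy)=\tfrac18\tr x\,\tr y.
\end{equation}
The exponent of $N$ in \eqref{eq:Wick} is $0$ if $\omega$ is noncrossing and at
most $-2$ otherwise. The noncrossing terms are exactly the formula for the
mixed moments of a semicircular element of variance $1/8$ which is free from
$x_1,\dots,x_l$; see \cite[Lectures 14 and 22]{NS}.

Now adjoin fermionic matrices $F_1,F_2,\dots$ one after another, starting from
$\Mat_N$. By a \emph{monomial of degree $l$} we mean a product, in any order, of
contractions from $\Mat_N$ and of $l$ letters from $F_1,F_2,\dots$. Its
\emph{free model} $W^\circ$ is obtained by replacing the $F_j$ by semicircular
elements of variance $1/8$, free from each other and from $\Mat_N$, in a
tracial $C^*$-probability space with trace $\tau$.

\begin{proposition}\label{prop:free}
A monomial $W$ of degree $l\ge1$ satisfies
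$|\tr W-\tau(W^\circ)|\le l^lN^{-2}$.
\end{proposition}

\begin{proof}
We use induction on $l$, the difference being zero in degree $0$. Let $F_j$ be
the latest letter in $W$, and suppose it occurs $l_0$ times. Rotate $W$
cyclically and apply \eqref{eq:Wick} to $F_j$. The crossing pairings contribute
at most $l_0^{l_0}N^{-2}$.

The noncrossing pairings have positive coefficients of sum at most $1$. Each
contributes a product of traces of monomials, whose nonzero degrees
$l_1,l_2,\dots$ sum to $l-l_0$. The same expression in the free models equals
$\tau(W^\circ)$. All of these traces have modulus at most $1$, so by induction
corresponding products differ by at most $\sum_{i\ge1}l_i^{l_i}N^{-2}$. It
remains to note that $\sum_{i\ge0}l_i^{l_i}\le\sum_{i\ge0} l_i\,l^{l-1}=l^l$.
\end{proof}

\section{Quantum Signs}\label{sec:sign}
The matrix $F$ has small compressions, but it is far from unitary. In this
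section we correct this in three steps. Fix $N\ge1$ and $M\ge10$, and put
$J=11M^9$.

\subsection{An approximate symmetry}
Adjoin fermionic matrices $F_1,\dots,F_J$ successively to $\Mat_N$, and define
\begin{equation}\label{eq:Z}
 Z_0=0,\qquad
 Z_j=Z_{j-1}+\tfrac12(1-Z_{j-1}^2)\,F_j\,(1-Z_{j-1}^2),\qquad Z=Z_J.
\end{equation}
The \emph{weight} of a noncommutative polynomial is the sum of the moduli of
its coefficients.

\begin{lemma}\label{lem:Z}
The matrix $Z$ is a Hermitian contraction with the following properties.
\begin{enumerate}
\item $\tr Z=0$ and $\tr(1-Z^2)\le M^{-3}$.
\item $\|xZy\|\le\frac J2\max(\rk x,\rk y)^{1/2}$ for all contractions
$x,y\in\Mat_N$.
\item $Z$ is a polynomial in $F_1,\dots,F_J$ of degree at most $5^J$ and weight
at most $2^{5^J}-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\|F_j\|\le1$, we have $\pm Z_j\le\pm Z_{j-1}+\frac12(1-Z_{j-1}^2)^2$.
As $|u|+\frac12(1-u^2)^2\le1$ on $[-1,1]$, every $Z_j$ is a contraction.

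Let $\varepsilon_j=\tr(1-Z_j^2)\ge0$. By \eqref{eq:moments} and the
Cauchy--Schwarz inequality, $\tr Z_j=\tr Z_{j-1}$ and
\[
 \varepsilon_j=\varepsilon_{j-1}
 -\tfrac1{32}\Big(\tr\big[(1-Z_{j-1}^2)^2\big]\Big)^2
 \le\varepsilon_{j-1}-\tfrac1{32}\varepsilon_{j-1}^4 .
\]
If $\varepsilon_J>0$, this gives
$\varepsilon_j^{-3}\ge\varepsilon_{j-1}^{-3}+\frac3{32}$ for every $j$, and so
$\varepsilon_J^{-3}\ge3J/32\ge M^9$. This proves (1).

For (2), apply Proposition \ref{prop:compress} to each increment in
\eqref{eq:Z}. This is allowed because $x(1-Z_{j-1}^2)$ and $(1-Z_{j-1}^2)y$ lie
in the algebra to which $F_j$ was adjoined.

For (3), suppose $Z_{j-1}$ has degree at most $d\ge1$ and weight at most $u-1$,
where $u\ge2$. Then $Z_j$ has degree at most $4d+1\le5d$ and weight at most
$u-1+u^4/2\le u^5-1$.
\end{proof}

\subsection{A delocalized subspace}
Let $E_+$ and $E_-$ be the spectral projections of $Z$ for the intervals
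$[1-1/M,1]$ and $[-1,-1+1/M]$, and let $E=1-E_+-E_-$. We have
$1-Z^2\ge E/M$ and $Z\ge\frac9{10}-\frac{19}{10}(E+E_-)$. Taking traces,
\begin{equation}\label{eq:E}
 \tr E\le M^{-2},\qquad \tr E_-\ge\tfrac13 .
\end{equation}
In the algebra containing $Z$, let $E'$ be the projection onto the first
$48\rank E$ coordinates, which exists because $48M^{-2}<1$. Adjoin one more
fermionic matrix $F_{J+1}$, and put
\[
 B=E_-F_{J+1}E',\qquad S_0=\mathbf 1_{[1/48,\,1]}(BB^*).
\]

\begin{lemma}\label{lem:S}
We have $S_0\le E_-$ and $\tr S_0\ge\tr E$. Moreover, $\|xS_0\|\le48/M$ for
every contraction $x\in\Mat_N$ with $\rk x\le M^{-2}$.
\end{lemma}

\begin{proof}
The first claim is clear. The matrix $B$ is a contraction with
$\rk B\le\tr E'$. Together with \eqref{eq:moments} and \eqref{eq:E}, this gives
\[
 \tfrac1{24}\tr E'\le\tfrac18\tr E_-\tr E'=\tr BB^*
 \le\tr S_0+\tfrac1{48}\tr E'.
\]
Hence $\tr S_0\ge\frac1{48}\tr E'=\tr E$. Finally $S_0\le48BB^*$, so Proposition
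\ref{prop:compress} yields
$\|xS_0\|^2\le48\|xE_-F_{J+1}E'\|^2\le48\cdot48M^{-2}$.
\end{proof}

\subsection{An exact symmetry}
We work in the algebra containing $F_{J+1}$. Apply the Gram--Schmidt process to
the columns of $E$ and to the columns of $S_0$, discarding zero vectors. This
gives orthonormal bases $\xi_1,\dots,\xi_p$ and $\zeta_1,\dots,\zeta_q$ of the
two ranges, and $p\le q$ by Lemma \ref{lem:S}. Put
$V=\sum_{i\le p}\zeta_i\xi_i^*$ and $S=VV^*$. We will use only the relations
$V^*V=E$ and $S\le S_0$, so any other choice of bases works equally well. The
quantum sign is
\begin{equation}\label{eq:Gamma}
 \Gamma=(ZE+E_+-E_-)+S-VZV^*+V\sqrt{1-Z^2}+\sqrt{1-Z^2}\,V^*.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sign}]
The projections $E_+$, $E_--S$, $E$ and $S$ are mutually orthogonal and sum to
$1$. On the ranges of the first two, $\Gamma$ acts as $1$ and $-1$. Identify the
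ranges of the last two by means of $V$. On their direct sum $\Gamma$ acts as
\[
 \begin{pmatrix}Z&\sqrt{1-Z^2}\\ \sqrt{1-Z^2}&-Z\end{pmatrix}.
\]
Hence $\Gamma$ is a symmetry.

The parenthesis in \eqref{eq:Gamma} is within $1/M$ of $Z$ in norm. Each of the
other four terms is a contraction having $S$ as a left or a right factor.
Lemmas \ref{lem:Z}(2) and \ref{lem:S} therefore give
\[
 \|x\Gamma y\|\le\frac{11M^9}{2}M^{-10}+\frac1M+4\cdot\frac{48}M
 \le\frac{200}M. \qedhere
\]
\end{proof}

Since $\|S\|_2=\|E\|_2\le1/M$, the same decomposition shows that
\begin{equation}\label{eq:L2}
 \|\Gamma-Z\|_2\le5/M.
\end{equation}

\section{Mean Values and Small Compressions}\label{sec:mean}
We return to the notation of Section \ref{sec:main}. For $0\le t\le k$, let
$\rho_{n,t}$ be the representation obtained by keeping only the first $t$
exponentials in \eqref{eq:rho}. Since $D_{t,j}$ is a symmetry,
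\[
 e^{\ii\theta D_{t,j}}=\cos\theta+\ii\sin\theta\,D_{t,j}.
\]

A word of length at most $\ell$ in Sanov's matrices has entries bounded by
$3^\ell$. For $\ell\ge2$ we have $3^\ell+1<4^\ell$, so the permutation
$\sigma_\ell(w)$ has no fixed point when $0<|w|\le\ell$. View $\rho_{n,t}(w)$ as
a block matrix indexed by $X$. It maps block $v$ to block $wv$, and therefore
\begin{equation}\label{eq:girth}
 \text{all diagonal blocks of $\rho_{n,t}(w)$ vanish if } 0<|w|\le n.
\end{equation}
For the rest of this section $n$ is large, $0\le t<k$, and $M=M_{t+1}$ is the
precision of the \emph{next} round. Note that $M\ge T(n^2)$.

\subsection{Traces of long words}

\begin{lemma}\label{lem:trace}
If $0<|w|\le M$, then $|\tr\rho_{n,t}(w)|\le11M\,2^{-M}$.
\end{lemma}

\begin{proof}
For $t=0$ the trace vanishes, because $M\le L$. Let $t\ge1$, so that $M_t=2^M$,
and write $w=s_1\cdots s_\ell$ in reduced form. It suffices to bound the
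normalized trace of each nonzero diagonal block. Such a block has the form
\begin{equation}\label{eq:block}
 y_0\,\sigma_L(s_1)\,y_1\cdots\sigma_L(s_\ell)\,y_\ell,
\end{equation}
where the $y_i$ are products of factors $\cos\theta\pm\ii\sin\theta\,\Gamma$.
In total there are $\ell$ such factors from each of the rounds $1,\dots,t$.

First replace each $\Gamma$ by the corresponding $Z$. All factors remain
contractions, so by \eqref{eq:L2} the trace changes by at most
$5\ell(M_1^{-1}+\dots+M_t^{-1})\le10M/M_t$.

By Lemma \ref{lem:Z}(3), the result is a linear combination of monomials over
$\Mat_{N_0}$, of degree at most $d=M_1k\,5^{11M_1^9}$ and total weight at most
$2^d$. We have $d\le2^{2^{M_1}}=T(2k+1)$, and hence
\[
 (2d)^d\le2^{2^d}\le T(2k+3)=2^L\le N_0.
\]
By Proposition \ref{prop:free}, passing to the free model changes the trace by
at most $(2d)^dN_0^{-2}\le1/N_0\le1/M_t$.

In the free model, the $y_i$ lie in an algebra which is free from
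$\Mat_{N_0}$. Write each of them as a scalar plus a centered element, and
expand \eqref{eq:block}. Every nonempty subword of consecutive letters of $w$
has trace zero under $\sigma_L$. Each term is thus a multiple of an alternating
product of centered elements, and its trace is zero.
\end{proof}

\subsection{Second-order freeness on small subspaces}
Let $m\le2^n$, and abbreviate $D_j=1_m\otimes D_{t+1,j}$. For
$r\in\Mat_m\otimes\C[\FF_2]$, write $r(w)\in\Mat_m$ for the coefficient of $w$.

\begin{proposition}\label{prop:local}
Let $x,y\in\Mat_m\otimes\End(\C^X)\otimes\Mat_{N_t}$ satisfy
$\rk x,\rk y\le M^{-21}$. Let $R=\rho_{n,t}(r)$, where $r$ is supported on words
of length at most $n$. Then
\begin{align}
 \|xD_jy\|&\le M^{-1/2}\|x\|\|y\|,\label{eq:first}\\
 \big\|x\big(D_jRD_{j'}-\delta_{jj'}\,r(e)\otimes1\big)y\big\|
 &\le M^{-1/2}\|x\|\|R\|\|y\|.\label{eq:second}
\end{align}
\end{proposition}

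\begin{proof}
We may assume that $x,y,R$ are contractions. View them as $p\times p$ matrices
over $\Mat_{N_t}$, where $p=m|X|\le2^{9n}$. Since $n$ is large,
$200p^4\le M^{1/2}$. Each entry of $x$ or $y$ has normalized rank at most
$pM^{-21}\le M^{-20}$. The matrix $D_j$ is diagonal, and its entry at the index
$\beta$ is $\Gamma_{\beta,j}=\Gamma_{t+1,v,j}$, where $v$ is the $X$-component of
$\beta$.

The entries of $xD_jy$ comprise $p^3$ terms
$x_{\alpha\beta}\Gamma_{\beta,j}y_{\beta\alpha'}$ in all. Each has norm at most
$200/M$ by Theorem \ref{thm:sign}, and \eqref{eq:first} follows.

The entries of $xD_jRD_{j'}y$ comprise $p^4$ terms
\[
 x_{\alpha\beta}\,\Gamma_{\beta,j}\,R_{\beta\beta'}\,\Gamma_{\beta',j'}\,
 y_{\beta'\alpha'}.
\]
Suppose that the two signs belong to different triples, and that the left one
was adjoined later. Then $x_{\alpha\beta}$ and
$R_{\beta\beta'}\Gamma_{\beta',j'}y_{\beta'\alpha'}$ both lie in the algebra to
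which it was adjoined, and both have normalized rank at most $M^{-20}$. By
Theorem \ref{thm:sign}, the term has norm at most $200/M$. The case where the
right sign was adjoined later is symmetric.

In the remaining terms $j=j'$, and $\beta,\beta'$ have the same $X$-component.
By \eqref{eq:girth}, these terms assemble to $xD_j(r(e)\otimes1)D_jy$. This
equals $x(r(e)\otimes1)y$, because $D_j$ is a symmetry commuting with $\Mat_m$.
\end{proof}

\section{Norm Asymptotics}\label{sec:norm}
For $K\ge1$, call a pencil $f$ \emph{$K$-normalized} if
$K^{-1}\le\lambda(f)\le K$ and the Fourier coefficient of $\lambda(f)^{-1}$ at
$e$ is the identity matrix. All coefficients of such a pencil have norm at
most $K$.

\subsection{A path of pencils}
Let $f$ be $K$-normalized. Let $\mathcal G=\lambda(f)^{-1}$, with Fourier
coefficients $\mathcal G(w)$. For $0\le\mu\le1$ and $s\in\Gen$, define
\begin{equation}\label{eq:path}
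\begin{gathered}
 b_s=\mu\,\mathcal G(s),\qquad c_s=(1-b_sb_s^*)^{-1},\\
 a_s=-c_sb_s,\qquad a_e=1+\sum_{s\in\Gen}(c_s-1),\qquad
 f_\mu=a_e+\sum_{s\in\Gen}a_s\otimes s.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:path}
Formula \eqref{eq:path} defines $K$-normalized pencils $f_\mu$ with $f_1=f$.
The coefficient of $\lambda(f_\mu)^{-1}$ at $s^{-1}$ is $b_s^*$. If
$\mu\le1/5$, then $f_\mu$ is positive in every unitary representation.
\end{lemma}

\begin{proof}
The matrix of $\mathcal G$ over $\ell^2(\FF_2)$ has entries
$\mathcal G_{u,v}=\mathcal G(uv^{-1})$. Compressing the inequality
$\mathcal G\ge K^{-1}$ to $\{e,s\}$ gives $\|\mathcal G(s)\|\le1-K^{-1}$, so $c_s$ is
well defined. From $b_{s^{-1}}=b_s^*$ we get $a_{s^{-1}}=a_s^*$.

The operator $\lambda(f)$ connects only neighbors in the tree with edges
$\{v,sv\}$. By the Schur complement formula, the inverse of its compression to
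the complement of a vertex $w$ has entries
$\mathcal G_{u,v}-\mathcal G_{u,w}\mathcal G_{w,v}$. These vanish when $w$ separates
$u$ from $v$. Taking $u=sw$ and $v=e$, we find that
$\mathcal G(sw)=\mathcal G(s)\mathcal G(w)$ whenever $sw$ is reduced.

By Haagerup's theorem \cite{Haagerup}, the map
$\lambda(w)\mapsto\mu^{|w|}\lambda(w)$ extends to a unital completely positive
map on $C^*_r(\FF_2)$. Let $\mathcal G_\mu$ be the image of $\mathcal G$ under this
map. Then $K^{-1}\le\mathcal G_\mu\le K$, $\mathcal G_\mu(e)=1$, and
$\mathcal G_\mu(sw)=b_s\mathcal G_\mu(w)$ whenever $sw$ is reduced. The coefficient
of $\lambda(f_\mu)\mathcal G_\mu$ at $w$ is
\[
 \mathcal G_\mu(w)+\sum_{s\in\Gen}c_sb_s
 \big(b_s^*\mathcal G_\mu(w)-\mathcal G_\mu(s^{-1}w)\big).
\]
The summand vanishes unless $w$ begins with $s$, in which case it equals
$c_s(b_sb_s^*-1)\mathcal G_\mu(w)=-\mathcal G_\mu(w)$. Thus
$\lambda(f_\mu)=\mathcal G_\mu^{-1}$, which proves all but the last claim. For
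that, note that $a_e\ge1$, while $\|a_s\|\le\mu/(1-\mu^2)<1/4$.
\end{proof}

Write $\partial=\mu\,\frac{d}{d\mu}$. We have $\partial b_s=b_s$,
$\partial c_s=2a_sa_s^*$ and $a_s^*b_s=b_s^*a_s$. Therefore
\begin{equation}\label{eq:ODE}
 \partial a_e=2\sum_{s\in\Gen}a_sa_s^*,\qquad
 \partial a_s=a_s-2a_sb_s^*a_s.
\end{equation}
In particular, the first and second $\partial$-derivatives of all coefficients
are $O(K^2)$ and $O(K^3)$, respectively.

\subsection{Outliers are rare}

\begin{lemma}\label{lem:rare}
Let $n$ be large, $0\le t<k$, and $M=M_{t+1}$. Let $f$ be $K$-normalized with
$K\le n$, and let $P$ be the spectral projection of $\rho_{n,t}(f)$ for
$(-\infty,\frac1{2K})$. Then $\tr P\le M^{-21}$.
\end{lemma}

\begin{proof}
Put $h=1-f/K$ and $\ell=2\lfloor\sqrt M\rfloor$. Then
$0\le\lambda(h)\le1-K^{-2}$, and the norms of the coefficients of $h^\ell$ sum to
at most $5^\ell$. On the range of $P$ we have
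$\rho_{n,t}(h)\ge1-\frac1{2K^2}$. Since $\ell$ is even, Lemma \ref{lem:trace}
gives
\[
 \Big(1-\frac1{2K^2}\Big)^\ell\tr P\le\tr\rho_{n,t}(h^\ell)
 \le\Big(1-\frac1{K^2}\Big)^\ell+5^\ell\cdot11M2^{-M}.
\]
Hence $\tr P\le e^{-\ell/(2K^2)}+10^\ell\cdot11M2^{-M}$. As $K\le n$ and
$M\ge T(n^2)$, this is at most $M^{-21}$ for large $n$.
\end{proof}

\subsection{The effect of one round}
Put $\mu_t=(\cos\theta)^{k-t}$ for $0\le t\le k$.

\begin{proposition}\label{prop:round}
There is an absolute constant $C_0$ with the following property. Let $n$ be
large, let $f$ be a $K$-normalized pencil of size at most $2^n$ with
$K\le n^{1/6}$, and let $0\le t<k$ and $\alpha\ge0$. Then
\[
 \rho_{n,t}(f_{\mu_t})\ge-\alpha\quad\Longrightarrow\quad
 \rho_{n,t+1}(f_{\mu_{t+1}})\ge-\alpha-C_0K^5\theta^3.
\]
\end{proposition}

\begin{proof}
Call the two matrices $H$ and $H'$. Let $a_s,b_s$ be evaluated at $\mu_t$, and
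write $M=M_{t+1}$, $D_j=D_{t+1,j}$ and $U_s=\rho_{n,t}(s)$.

\smallskip
\emph{Taylor expansion.} We have
$\log\mu_{t+1}-\log\mu_t=\theta^2/2+O(\theta^4)$, and
\[
 \rho_{n,t+1}(g_j)=\big(1-\tfrac12\theta^2\big)U_{g_j}
 +\ii\theta\,U_{g_j}D_j+O(\theta^3).
\]
Put $A_j=\ii\,a_{g_j}\otimes U_{g_j}$. By \eqref{eq:ODE},
\begin{equation}\label{eq:Taylor}
 H'=H+\theta H_1+\theta^2H_2+O(K^3\theta^3),
\end{equation}
where
\[
 H_1=\sum_{j=1}^2\big(A_jD_j+D_jA_j^*\big),\qquad
 H_2=\sum_{s\in\Gen}\big(a_sa_s^*\otimes1-a_sb_s^*a_s\otimes U_s\big).
\]
Note that $\|H\|\le5K$, $\|H_1\|\le4K$ and $\|H_2\|\le8K^2$.

\smallskip
\emph{Reduction to the outliers.} Let $P$ be the spectral projection of $H$ for
$(-\infty,\frac1{2K})$, and let $Q=1-P$. On the range of $Q$ we have
$QHQ\ge\frac1{2K}$. We also have $QH'Q\ge\frac1{4K}$ there, because
$H'-H=O(K\theta)$ and $K^2\theta\le\pi n^{-2/3}$. Let $G$ and $G'$ be the
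inverses of these two compressions, extended by zero. Both are $O(K)$, and
$G'-G=O(K^3\theta)$.

The Hermitian matrix $H'-H'G'H'$ annihilates the range of $Q$, and
$H'G'H'\ge0$. Hence $H'\ge P(H'-H'G'H')P$. Since $QHP=0$, we have
$QH'P=\theta QH_1P+O(K^2\theta^2)$. Substituting this and \eqref{eq:Taylor}, we
obtain
\begin{equation}\label{eq:Schur}
 H'\ge PHP+\theta\,PH_1P+\theta^2P(H_2-H_1GH_1)P+O(K^5\theta^3).
\end{equation}
Here $PHP\ge-\alpha$. By Lemma \ref{lem:rare}, Proposition \ref{prop:local}
applies with $x\in\{P,PA_j\}$ and $y\in\{P,A_{j'}^*P\}$. In particular,
\eqref{eq:first} gives
\begin{equation}\label{eq:H1}
 \|PH_1P\|\le4KM^{-1/2}.
\end{equation}
Since $2^nM^{-1/2}\le\theta^2$ for large $n$, it remains only to prove that
\begin{equation}\label{eq:cancel}
 P(H_2-H_1GH_1)P=O(K^2\theta).
\end{equation}

\smallskip
\emph{Polynomial approximation.} Define
\[
 q(u)=\frac1{5K}\sum_{l=0}^{n-2}\Big(1-\frac u{5K}\Big)^l .
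\]
We have $|q|\le2^n$ on $[-5K,5K]$. For $u\in[\frac1{2K},5K]$ and large $n$,
\[
 |q(u)-u^{-1}|\le2Ke^{-(n-1)/(10K^2)}\le\theta .
\]
Let $r=q(f_{\mu_t})$, which is supported on words of length at most $n-2$, and
let $R=\rho_{n,t}(r)=q(H)$. Applying the last estimate to $H$ gives
$G=R-PRP+O(\theta)$. In view of \eqref{eq:H1}, it follows that
\begin{equation}\label{eq:GR}
 PH_1GH_1P=PH_1RH_1P+O(K^2\theta).
\end{equation}
Applying the same estimate to $\lambda(f_{\mu_t})$, and using Lemma
\ref{lem:path}, gives
\begin{equation}\label{eq:coeff}
 \|r(e)-1\|\le\theta,\qquad\|r(s^{-1})-b_s^*\|\le\theta .
\end{equation}

\smallskip
\emph{The cancellation.} The matrix $H_1RH_1$ is the sum over $j,j'$ of
\begin{multline*}
 A_jD_j[RA_{j'}]D_{j'}+A_jD_j[R]D_{j'}A_{j'}^*\\
 +D_j[A_j^*RA_{j'}]D_{j'}+D_j[A_j^*R]D_{j'}A_{j'}^* .
\end{multline*}
Each bracket is the image under $\rho_{n,t}$ of an element supported on words
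of length at most $n$. When $j=j'$, and with $s=g_j$, the coefficients of these
four elements at $e$ are
\[
 \ii\,r(s^{-1})a_s,\qquad r(e),\qquad a_s^*r(e)a_s,\qquad-\ii\,a_s^*r(s).
\]
Therefore \eqref{eq:second} yields
\begin{multline*}
 PH_1RH_1P=P\sum_{s\in\Gen}
 \big(a_sr(e)a_s^*\otimes1-a_sr(s^{-1})a_s\otimes U_s\big)P\\
 +O(K^22^nM^{-1/2}).
\end{multline*}
By \eqref{eq:coeff}, the right side is $PH_2P+O(K^2\theta)$. Together with
\eqref{eq:GR}, this proves \eqref{eq:cancel}.
\end{proof}

\subsection{Pencils and strong convergence}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
We may assume $\|\lambda(h)\|=1$. Since then $\|\rho_n(h)\|\le5$, we may also
assume that $n$ is large. Put $K=n^{1/6}\ge3$ and
\[
 \tilde f=\max\spec\lambda(h)+\frac3K-h,\qquad\text{so that}\qquad
 \frac3K\le\lambda(\tilde f)\le3.
\]
The coefficient $u$ of $\lambda(\tilde f)^{-1}$ at $e$ satisfies
$1/3\le u\le K/3$. Hence $f=u^{1/2}\tilde fu^{1/2}$ is $K$-normalized.

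We have $\mu_0=(\cos\theta)^k\le e^{-k\theta^2/2}=e^{-\pi^2/2}<1/5$, so
$\rho_{n,0}(f_{\mu_0})\ge0$ by Lemma \ref{lem:path}. At the other end,
$f_{\mu_k}=f$ and $\rho_{n,k}=\rho_n$. Applying Proposition \ref{prop:round}
$k$ times, we obtain
\[
 \rho_n(f)\ge-C_0K^5k\theta^3=-C_0\pi^3n^{-1/6}.
\]
As $u^{-1}\le3$, it follows that $\rho_n(\tilde f)\ge-3C_0\pi^3n^{-1/6}$, which
gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We follow the linearization argument of \cite{Pisier}. Let $\mathcal Q$ be the
quotient of the $C^*$-algebra of bounded sequences in
$\prod_n\Mat_{\dim\rho_n}$ by the ideal of sequences tending to zero in norm.
Represent $\mathcal Q$ faithfully and unitally on a Hilbert space $\mathcal H$. The
sequence $(\rho_n)$ defines a unitary representation $\rho_\infty$ of $\FF_2$
in $\mathcal Q$, and $\|\rho_\infty(z)\|=\limsup_n\|\rho_n(z)\|$.

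If $h$ is a pencil of any size with $\lambda(h)\ge0$, then Theorem
\ref{thm:rate} applied to $-h$ shows that $\rho_\infty(h)\ge0$. Thus
$\lambda(s)\mapsto\rho_\infty(s)$ defines a unital completely positive map on
the span of $1$ and $\lambda(\Gen)$. By Arveson's extension theorem
\cite[Theorem 7.5]{Paulsen}, it extends to a unital completely positive map
$\Theta\colon C^*_r(\FF_2)\to B(\mathcal H)$. A unitary whose image is unitary lies
in the multiplicative domain of $\Theta$ \cite[Theorem 3.18]{Paulsen}. Hence
$\Theta$ is a $*$-homomorphism, and
\[
 \limsup_{n\to\infty}\|\rho_n(z)\|=\|\Theta(\lambda(z))\|\le\|\lambda(z)\|.
\]

For the opposite inequality, let $\tau$ now denote the canonical trace on
$C^*_r(\FF_2)$. For each fixed $l$ and all sufficiently large $n$,
\eqref{eq:girth} gives
\[
 \|\rho_n(z)\|^{2l}\ge\tr\rho_n\big((z^*z)^l\big)
 =\tau\big(\lambda(z^*z)^l\big).
\]
Since $\tau$ is faithful, the $2l$th root of the right side tends to
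$\|\lambda(z)\|$ as $l\to\infty$. This proves \eqref{eq:strong}.
\end{proof}

\end{document}
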